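\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\MM}{\mathbb M}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}
\newcommand{\bN}{\mathbf N}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Dv}{\check{\mathcal D}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\tpsi}{\tilde\psi}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
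\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\Sh}{Sh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Andr\'e--Oort for mixed variations]{On the Andr\'e--Oort conjecture for variations of mixed Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a family of mixed motives whose pure graded pieces come from abelian varieties. Its period domain is usually not that of a mixed Shimura variety. We prove Klingler's Andr\'e--Oort conjecture for the absolutely special points of every such family, over a base of any dimension. More generally, we prove the non-density predicted by the Zilber--Pink conjecture for the CM fibres in which only some isotypic components of the extension data split. As an application, the CM curves of genus three whose Ceresa cycle is torsion modulo algebraic equivalence are not Zariski dense in moduli.
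\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The Andr\'e--Oort conjecture is a theorem for pure and mixed Shimura varieties \cite{Ts,PST,Gao}, and a proof of the Zilber--Pink conjecture for these varieties has just been announced \cite{OAI}. Klingler \cite{Kl} extended both conjectures to all admissible variations of mixed Hodge structures. Beyond the Shimura case, the literature deals mostly with special subvarieties of positive dimension. Chen \cite{Chen} treated the non-factor ones of Shimura type. His theorem was extended by Richard--Ullmo \cite{RU} and Baldi--Klingler--Ullmo \cite{BKU}, and to mixed variations by Baldi--Urbanik \cite{BU}. These arguments are geometric and do not reach special points.

This paper treats special points, and more general atypical points, for the mixed variations built from abelian motives. Examples come from algebraic cycles and higher Chow cycles on abelian schemes, from iterated integrals on families of curves, and from polylogarithms.

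\subsection{Hodge locus}
Let $S$ be a smooth connected complex quasi-projective variety and $\VV$ an admissible graded-polarizable variation of integral mixed Hodge structure on $S$. Write $\MT_s$ for the Mumford--Tate group of $\VV_s$ and $\bP$ for the generic Mumford--Tate group. Parallel transport gives a copy $\bP_s\supset\MT_s$ of $\bP$ at each point. The unipotent radical of $\bP$ is $\bU=W_{-1}\bP$, and $\bG=\bP/\bU$ is the generic Mumford--Tate group of $\Gr^W\VV$. The local period maps $\tpsi$ take values in one $\bP(\CC)$-orbit $\Dv$ of filtrations.

Let $\bQ$ be a connected $\QQ$-group with $\MT_s\subset\bQ\subset\bP_s$. The orbit $\bQ(\CC)\tpsi(s)$ has codimension
\[
c(\bQ)=\dim\ (\fp/\fq)_\CC/F^0
\]
in $\Dv$. Its preimage under $\tpsi$ is the germ $Z(s,\bQ)$ at $s$ of the Hodge locus defined by $\bQ$. This germ has codimension at most $c(\bQ)$ in $S$.

\begin{definition}
The pair $(s,\bQ)$ is \emph{atypical} if $\dim Z(s,\bQ)>\dim S-c(\bQ)$. The point $s$ is \emph{special} if $\MT_s$ is a torus.
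\end{definition}

\subsection{Andr\'e--Oort conjecture for variations of mixed Hodge structures}

\subsubsection{The conjectures}
The variation $\VV$ is \emph{of Shimura type} if $\fp=F^{-1}\fp$. Equivalently, the Hodge types of $\fp$ are among
\[
(-1,1),\ (0,0),\ (1,-1),\ (-1,0),\ (0,-1),\ (-1,-1),
\]
so that $\bP$ is the group of a mixed Shimura datum. The period map is \emph{dominant} if its generic rank is $\dim\Dv$.

\begin{conjecture}[{Andr\'e--Oort, \cite[\S5]{Kl}}]\label{conj:AO}
If the special points are Zariski dense in $S$, then $\VV$ is of Shimura type with dominant period map.
\end{conjecture}

\begin{conjecture}[Zilber--Pink, \cite{Kl,BKU,BU}]\label{conj:ZP}
The points $s$ that belong to an atypical pair are not Zariski dense in $S$.
\end{conjecture}

\subsubsection{Arithmetic variations}
We shall need Galois conjugates of Hodge-theoretic data. Suppose that $S$ is defined over a number field $K\subset\Qbar\subset\CC$.

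\begin{definition}\label{def:arith}
The variation $\VV$ is \emph{arithmetic with abelian graded pieces} if the following two conditions hold.
\begin{enumerate}
\item[(A1)] The local system $\VV\otimes\hat\ZZ$ comes from a lisse \'etale sheaf on the $K$-variety $S$, whose arithmetic monodromy lies in $\bP(\Af)$.
\item[(A2)] For some abelian scheme $\pi:\mathcal A\to S$, the variation $\Gr^W\VV_\QQ$ embeds in a tensor construction on $R^1\pi_*\QQ$, compatibly with the \'etale structures.
\end{enumerate}
\end{definition}

Nothing is assumed about the weights or the Hodge types of $\fu$. For $s\in S(\Qbar)$ and $\sigma\in\Gal(\Qbar/K)$, condition (A1) provides an isomorphism $\sigma_*:\VV_s\otimes\hat\ZZ\to\VV_{\sigma s}\otimes\hat\ZZ$.

\begin{definition}\label{def:abs}
A pair $(s,\bQ)$ with $s\in S(\Qbar)$ is \emph{absolute} if for every $\sigma\in\Gal(\Qbar/K)$ there is a connected $\QQ$-group $\bQ^\sigma$ with
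\[
\MT_{\sigma s}\subset\bQ^\sigma\subset\bP_{\sigma s},\qquad \sigma_*(\fq\otimes\Af)=\fq^\sigma\otimes\Af .
\]
A special point $s$ is \emph{absolutely special} if $(s,\MT_s)$ is absolute.
\end{definition}

In a geometric family, a group defined by absolute Hodge tensors is absolute. This applies to every condition imposed by relations between algebraic cycles. Conjecturally all Hodge tensors are absolute Hodge.

\begin{definition}\label{def:iso}
The pair $(s,\bQ)$ is \emph{isotypic} if
\begin{enumerate}
\item[(i)] the Mumford--Tate group $\bT_s$ of $\Gr^W\VV_s$ is a torus, and it is the image of $\bQ$ in $\bP_s/\bU_s$;
\item[(ii)] $\Gr^W(\fq\cap\fu_s)$ is a sum of isotypic components of the Hodge structure $\Gr^W\fu_s$.
\end{enumerate}
\end{definition}

If $s$ is special, then $(s,\MT_s)$ is isotypic, the sum in (ii) being empty. If $\Gr^W\fu_s$ is multiplicity free, then (ii) is automatic.

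\subsection{Statements of the main results}

\begin{theorem}\label{thm:main}
Let $\VV$ be arithmetic with abelian graded pieces. The points $s\in S(\Qbar)$ that belong to an absolute, isotypic and atypical pair $(s,\bQ)$ are not Zariski dense in $S$.
\end{theorem}

The first consequence is Conjecture \ref{conj:AO} for absolutely special points.

\begin{corollary}\label{cor:AO}
Let $\VV$ be arithmetic with abelian graded pieces, and let $Z$ be an irreducible component of the Zariski closure of a set of absolutely special points. Then the restriction of $\VV$ to the smooth locus of $Z$ is of Shimura type with dominant period map.
\end{corollary}

The next two consequences involve no hypothesis of absoluteness. They use Theorem \ref{thm:main} at points that need not be special.

Let $\pi:\mathcal A\to S$ be an abelian scheme over $\Qbar$, and let $\zeta\in\mathrm{CH}^p(\mathcal A)$ be homologically trivial on the fibres. Its normal function has a class in $H^1(S(\CC),\mathbb H)$, where $\mathbb H=R^{2p-1}\pi_*\QQ(p)$.

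\begin{corollary}\label{cor:Griff}
Let $\MM$ be a quotient variation of $\mathbb H$ whose very general fibre is a simple Hodge structure, and such that $F^{-1}\MM\ne\MM$. Assume that the class of $\zeta$ in $H^1(S(\CC),\MM)$ is non-zero. Then there is a dense Zariski open subset $S'\subset S$ with the following property. For every $s\in S'(\Qbar)$ such that $\mathcal A_s$ has complex multiplication, $\zeta_s$ has infinite order modulo algebraic equivalence.
\end{corollary}

\begin{corollary}\label{cor:Ceresa}
There is a dense Zariski open subset of $\mathcal M_3$ on which every curve with CM Jacobian has a Ceresa cycle of infinite order modulo algebraic equivalence.
\end{corollary}

\begin{remark}
CM curves are dense in $\mathcal M_3$. Ceresa's theorem \cite{Ce} concerns very general curves and says nothing about them. Bloch \cite{Bl} proved the conclusion for one CM curve, the Fermat quartic. The results of Gao--Zhang \cite{GZ} and Kerr--Tayou \cite{KT} concern the vanishing of the cycle in the Chow group or in the intermediate Jacobian. On an open set they allow countably many exceptions, finitely many in each degree for the Chow group.
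\end{remark}

\begin{remark}
We do not prove Conjectures \ref{conj:AO} and \ref{conj:ZP} in full. First, the graded pieces must be abelian. Second, the pairs must be absolute. A proof that Hodge classes on smooth projective varieties are absolute has been announced \cite{Go}, but we would need the mixed analogue. Third, condition (ii) of Definition \ref{def:iso} excludes linear relations with unbounded coefficients between extension classes of the same type. We use neither \cite{Go} nor \cite{OAI}.
\end{remark}

\subsection{Strategy of the proof}
We follow the method of Pila and Zannier \cite{PZ}, in the form given to it for atypical intersections by Habegger--Pila \cite{HP} and Daw--Ren \cite{DR}. The target of the period map is no longer an algebraic variety, and it has no Galois action. Two steps must therefore be carried out on $S$ itself.

\begin{enumerate}
\item[1.] We bound the height of $\fq$ by a power of the number of period points of the conjugates of $s$ (Proposition \ref{prop:height}). The graded part of $\fq$ is controlled by the known bounds for CM points. The remaining datum is a denominator, which we control by Galois elements that act through the weight cocharacter. This adapts Lang's use of homotheties, and Gao's bound \cite{Gao} for the order of a special point of a mixed Shimura variety.
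\item[2.] Point counting then yields algebraic one-parameter families of orbits that meet the period image in excess dimension. We show that if this happens on a dense subset of $S$, then it is explained by a normal subgroup of $\bP$ (Proposition \ref{prop:geom}). The theorem follows by induction. The idea of studying such intersections on the period torsor comes from Baldi--Urbanik \cite{BU}.
\end{enumerate}

Section \ref{sec:count} collects what we need on point counting and CM points, and Section \ref{sec:period} what we need on mixed period maps. Section \ref{sec:iso} studies isotypic pairs. The main results are proved in Section \ref{sec:main}, and Proposition \ref{prop:geom} in Section \ref{sec:geom}.

\medskip
\noindent\textbf{\textit{Notations.}} Algebraic groups are written in boldface and their Lie algebras in gothic type. We write $\Gr$ for $\Gr^W$. Heights are absolute and multiplicative, and the height of a subspace is that of its Pl\"ucker point. Definable means definable in $\RR_{\mathrm{an,exp}}$. Implied constants never depend on the pair $(s,\bQ)$.

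\section{Some results on point counting and CM points}\label{sec:count}

\subsection{The counting theorem}
A \emph{block of degree at most $\delta$} in $\RR^N$ is a connected definable $C^1$ submanifold contained in a real algebraic set of the same dimension and of degree at most $\delta$. We use Pila's refinement of the Pila--Wilkie theorem.

\begin{theorem}[{\cite[Theorem 3.6]{Pila}}]\label{thm:PW}
Let $Y\subset\RR^N$ be definable, let $k\ge1$ and let $\epsilon>0$. There are constants $C$ and $\delta$ with the following property. For every $H\ge1$, the algebraic points of $Y$ of degree at most $k$ and height at most $H$ lie in at most $CH^\epsilon$ blocks of degree at most $\delta$ contained in $Y$.
\end{theorem}

\begin{remark}\label{rem:arcs}
Any two points of such a block are joined in it by a finite chain of definable arcs, each contained in a real algebraic curve of degree at most $\delta$. Indeed, a general linear projection to a space of the same dimension is finite on the algebraic set and is a chart for the block near a given point. Locally we may therefore lift line segments, and the block is connected.
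\end{remark}

\subsection{CM points}
Let $(\bG,X)$ be a Shimura datum of abelian type, where $\bG$ is the Mumford--Tate group of a sum of polarizable Hodge structures. Let $w:\mathbb G_m\to\bG$ be the weight cocharacter. It is central and defined over $\QQ$, and we normalize it to act by $t^j$ in weight $j$. Let $\mathcal K\subset\bG(\Af)$ be neat, and let $\Sh$ be a connected component of $\Sh_{\mathcal K}(\bG,X)$, defined over a number field $K$.

For $x$ in the corresponding component $X^+$ of $X$, write $[x]\in\Sh$ for its image and $\mu_x\in\fg_\CC$ for the derivative of its Hodge cocharacter. If $x$ is a CM point with Mumford--Tate torus $\bT$, then $\mu_x$ is algebraic of bounded degree, and its Galois conjugates span $\ft_\CC$.

\begin{theorem}\label{thm:CM}
Let $\mathfrak S\subset X^+$ be a finite union of Siegel sets. There is $\kappa>0$ such that every CM point $x\in\mathfrak S$ satisfies
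\[
H(\mu_x)\ll[K([x]):K]^\kappa .
\]
\end{theorem}

This is the arithmetic input of the Andr\'e--Oort theorem. Daw and Orr \cite{DO} bound the height by a power of the discriminant of the point. The discriminant is bounded by a power of the degree in \cite{Ts} for $\mathcal A_g$, and in \cite{BSY,PST} in general.

The tower of levels above $\Sh$ defines a representation $\rho_x:\Gal(\Qbar/K([x]))\to\bG(\Af)$.

\begin{lemma}\label{lem:homothety}
There are integers $n_0,b_0\ge1$ with the following property. For every CM point $x$ there is $1\le b\le b_0$ such that the image of $\rho_x$ contains $w(a)^b$ for all $a\in\hat\ZZ^\times$ with $a\equiv1\pmod{n_0}$.
\end{lemma}

\begin{proof}
Let $L$ be the compositum of $K$, of $\QQ(i)$ and of the splitting field of $\bT$. Its degree $2b$ is bounded. By the reciprocity law for canonical models \cite[\S12]{Mi}, the Artin symbol of a finite id\`ele $a$ of $L$ acts on the points of the tower attached to $x$ through the reflex norm $r(a)\in\bT(\Af)$. For $a\in\hat\ZZ^\times$, the element $r(a)$ is the product of the values at $a$ of the $2b$ conjugates of the Hodge cocharacter. Complex conjugation commutes with the Galois action on the cocharacters of $\bT$, and $w$ is rational. So these conjugates fall into $b$ pairs, each with product $w$, up to a fixed sign convention. Thus $r(a)=w(a)^{\pm b}$.

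Choose $n_0$ such that $w(a)\in\mathcal K$ whenever $a\equiv1\pmod{n_0}$. For such $a$, any lift of the Artin symbol fixes $[x]$, and its image under $\rho_x$ is $w(a)^{\pm b}$.
\end{proof}

\section{Mixed period maps and their definability}\label{sec:period}

All our statements may be checked after enlarging $K$ and passing to a finite \'etale cover of $S$. We therefore assume that the monodromy of $\VV$ is neat and lies in $\bP(\QQ)$. Let $V$ be a fixed fibre of $\VV$.

\subsection{The period torsor}\label{ss:torsor}
The flat bundle of $\VV$ has a canonical algebraic structure with regular connection, and the Hodge filtration is algebraic for it. The frames that respect the $\bP$-structure form an algebraic $\bP_\CC$-torsor $\mathcal P\to S$ with an algebraic flat connection. Reading the Hodge filtration in a frame defines an algebraic map $\phi:\mathcal P\to\Dv$. The restrictions of $\phi$ to the leaves of the connection are the maps $g\tpsi$ with $g\in\bP(\CC)$.

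We write $m$ for the generic rank of $\tpsi$, and $S^\circ\subset S_\CC$ for the Zariski open set where the rank equals $m$.

\subsection{Definability}
A real mixed Hodge structure $z$ has a canonical real grading $Y(z)$ of its weight filtration, given by the $\mathfrak{sl}_2$-splitting. This grading is functorial and compatible with tensor products. It therefore lies in the real Lie algebra of the Mumford--Tate group.

\begin{theorem}\label{thm:def}
There is a finite cover of $S^\circ$ by simply connected definable open sets, with lifts of the period map, that has the following properties. Let $\cF$ be the disjoint union of these sets.
\begin{enumerate}
\item The map $\tpsi:\cF\to\Dv$ is definable.
\item The graded period map sends $\cF$ into a finite union of Siegel sets.
\item The gradings $Y(\tpsi(y))$, for $y\in\cF$, are bounded in $\End(V_\RR)$.
\end{enumerate}
\end{theorem}

This is the content of the proof of the definability of mixed period maps \cite[\S5]{BBKT}. Part (2) is due to Bakker--Klingler--Tsimerman \cite{BKT} and part (3) to Brosnan--Pearlstein \cite{BP}. Over $\cF$ we identify all fibres of $\VV$ with $V$.

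\begin{lemma}\label{lem:fixedQ}
Let $\bQ\subsetneq\bP$ be a $\QQ$-subgroup. The points of $\cF$ whose Mumford--Tate group lies in $\bQ$ have non-dense image in $S$.
\end{lemma}

\begin{proof}
The group $\bQ$ is the stabilizer of a rational line in a representation of $\bP$. The condition says that this line is spanned by a Hodge class. It is a definable condition, so the set has finitely many connected components. Each lies in a component of a locus of Hodge classes, which is algebraic by \cite{BPS} and contains no Hodge generic point.
\end{proof}

\subsection{Monodromy and the Ax--Schanuel theorem}\label{ss:quot}
Let $\bN$ be a connected normal $\QQ$-subgroup of $\bP$. A faithful representation of $\bP/\bN$ defines an admissible variation $\VV_\bN$ with generic Mumford--Tate group $\bP/\bN$. We write $\Dv_\bN$ for its space of filtrations and $m_\bN$ for the generic rank of its period map. The connected components of the fibres of $\Dv\to\Dv_\bN$ are the $\bN(\CC)$-orbits.

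\begin{theorem}\label{thm:AS}
Let $Y\subset S$ be an irreducible analytic germ whose Zariski closure $F$ contains a Hodge generic point of $S$. Let $\bN$ be the connected algebraic monodromy group of the smooth locus of $F$.
\begin{enumerate}
\item The group $\bN$ is normal in $\bP$, and the period map of $\VV_\bN$ is constant on $F$. In particular $\tpsi(Y)$ lies in one orbit $\bN(\CC)z$.
\item We have $\dim F+\dim\tpsi(Y)^{\mathrm{Zar}}\ge\dim\bN(\CC)z+\dim Y$.
\end{enumerate}
\end{theorem}

Part (1) is Andr\'e's normality theorem together with the theorem of the fixed part \cite{An}. Part (2) follows from the Ax--Schanuel theorem of Chiu \cite{Chiu} and Gao--Klingler \cite{GK}.

\subsection{Arithmetic variations}\label{ss:arith}
From now on $\VV$ satisfies (A1) and (A2). We record three consequences.

First, $\bG$ is a quotient of the generic Mumford--Tate group of $\mathcal A$, so it belongs to a Shimura datum $(\bG,X)$ of abelian type. After enlarging $K$ and passing to a finite cover, the graded period map is a $K$-morphism $S\to\Sh$. The \'etale sheaf $\Gr\VV\otimes\Af$ is the pullback of the standard sheaf on $\Sh$.

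Second, Hodge classes on abelian varieties are absolute Hodge \cite{De}. Hence $\sigma_*$ carries the Mumford--Tate group of $\Gr\VV_s$ to that of $\Gr\VV_{\sigma s}$, over $\Af$. In every representation of $\bG$, it carries each Hodge substructure to a Hodge substructure with the same Hodge numbers, again after tensoring with $\Af$.

Third, each quotient variation $\VV_\bN$ again satisfies (A1) and (A2).

\section{Isotypic pairs}\label{sec:iso}

\subsection{A criterion for atypicality}
The following consequence of Griffiths transversality holds for every pair $(s,\bQ)$. For pure variations, compare \cite{BKU}.

\begin{lemma}\label{lem:trans}
If $F^{-1}(\fp/\fq)\neq(\fp/\fq)_\CC$, then $(s,\bQ)$ is atypical.
\end{lemma}

\begin{proof}
Put $z=\tpsi(s)$. Near $(s,1)$, the pairs $(t,g)\in S\times\bP(\CC)$ with $\tpsi(t)=gz$ form a manifold $E$ of dimension $\dim S+\dim F^0\fp$. The fibre of $E\to\bP(\CC)/\bQ(\CC)$ through $(s,1)$ has dimension $\dim Z(s,\bQ)+\dim F^0\fq$. The target has dimension $c(\bQ)+\dim F^0\fp-\dim F^0\fq$.

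Suppose that $(s,\bQ)$ is not atypical. Then the codimension of the fibre equals the dimension of the target, so the map is a submersion somewhere. By transversality, $g^{-1}dg$ takes values in $F^{-1}\fp$ on $E$. Hence $\fp_\CC=F^{-1}\fp+\fq_\CC$.
\end{proof}

\subsection{A description of isotypic pairs}\label{ss:param}
Let $(s,\bQ)$ be isotypic with $s\in S^\circ$, and choose $y\in\cF$ above $s$. We can then view $\bQ$ as a subgroup of $\bP$. Put $z=\tpsi(y)$, and let $x\in X$ be the graded period point. The \emph{parameter} of the pair is
\[
q=(\fq_\CC,\mu_x)\in\Grass(\fp_\CC)\times\fg_\CC .
\]

\begin{lemma}\label{lem:param}\hfill
\begin{enumerate}
\item Given $z$, there are at most $2^{\dim\bU}$ possibilities for $\bQ$.
\item The parameters of all isotypic pairs lie in finitely many $\bP(\CC)$-orbits.
\item On each of these orbits there is an equivariant algebraic family $(A_q)$ of subvarieties of $\Dv$ such that $A_q=\bQ(\CC)z$ when $q$ is the parameter of a pair.
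\end{enumerate}
\end{lemma}

\begin{proof}
Choose a maximal torus $\tilde\bT$ of $\MT_s$. It maps isomorphically onto $\bT_s$. By Definition \ref{def:iso}, $\fq_\CC$ is the sum of $\tilde\ft_\CC$ and of some of the weight spaces of $\tilde\bT$ in $\fu_\CC$. This proves (1).

Conjugate $\tilde\bT_\CC$ into a fixed maximal torus of $\bP_\CC$. The algebra $\tilde\ft_\CC$ is spanned by the lifts of the Galois conjugates of $\mu_x$. These lifts have bounded integer eigenvalues on $V_\CC$, and the Lie algebra of the fixed torus contains only finitely many such elements. This proves (2).

The semisimple elements of $\fq_\CC$ that lift $\mu_x$ form one $\bQ(\CC)$-conjugacy class. Deligne's bigrading of $z$ provides one of them, and the filtration by its eigenvalues is $z$. So $\bQ(\CC)z$ is the set of filtrations defined by these lifts. This description depends only on $q$ and is equivariant, which proves (3).
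\end{proof}

\begin{lemma}\label{lem:stable}
Let $(s,\bQ)$ be absolute and isotypic.
\begin{enumerate}
\item Each pair $(\sigma s,\bQ^\sigma)$ is absolute and isotypic, and $c(\bQ^\sigma)=c(\bQ)$.
\item If $\bN$ is as in \S\ref{ss:quot}, then $(s,\bQ\bN/\bN)$ is absolute and isotypic for $\VV_\bN$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \S\ref{ss:arith}, $\sigma_*$ carries $\bT_s$ to $\bT_{\sigma s}$, and hence weight spaces to weight spaces. It also carries $\Gr\fq$ to $\Gr\fq^\sigma$, so these have the same Hodge numbers. Since $(\bQ^\sigma)^\tau=\bQ^{\tau\sigma}$, this gives (1).

For (2), morphisms of mixed Hodge structures are strict. So $\Gr\fu$ and $\Gr(\fq\cap\fu)$ map onto their counterparts for $\VV_\bN$. A surjection of semisimple objects takes a sum of isotypic components onto a sum of isotypic components. The other conditions pass directly to the quotient.
\end{proof}

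\subsection{Galois conjugates and heights}
Let $(s,\bQ)$ be absolute and isotypic, and assume that all conjugates of $s$ lie in $S^\circ$. Choose a point $y_\sigma\in\cF$ above each conjugate $\sigma s$. Let $z_\sigma$, $x_\sigma$ and $q_\sigma$ be the period point, the graded period point and the parameter of $(\sigma s,\bQ^\sigma)$. Put
\[
n(s)=\#\{z_\sigma:\sigma\in\Gal(\Qbar/K)\}.
\]
We count period points, and not points of $S$, because the period map need not be quasi-finite.

\begin{proposition}\label{prop:height}
The points $q_\sigma$ are algebraic of bounded degree. There is $\lambda>0$, independent of $(s,\bQ)$, such that $H(q_\sigma)\ll n(s)^\lambda$ for all $\sigma$.
\end{proposition}

\begin{proof}
Write $n=n(s)$. By Lemma \ref{lem:stable} the situation is symmetric in the conjugates, so we may take $\sigma=1$ and drop it from the notation. The assertion on degrees holds because $\fq$ is rational and $\mu_x$ has bounded degree.

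\medskip\noindent\textbf{Step 1. The graded part.}
The point $z_\sigma$ determines $[x_\sigma]=\sigma[x]$. So $[K([x]):K]\le n$, and Theorems \ref{thm:CM} and \ref{thm:def}(2) give $H(\mu_x)\ll n^\kappa$.

The space $\ft_\CC$ is spanned by the conjugates $\mu'$ of $\mu_x$. Each weight space of $\bT_s$ in $\Gr\fu_\CC$ is the common kernel of operators $\operatorname{ad}\mu'-j(\mu')$, where the $j(\mu')$ are bounded integers. Since the pair is isotypic, $\Gr\fq_\CC$ is the sum of $\ft_\CC$ and of some of these weight spaces. Hence the height of $\Gr\fq$ is bounded by a power of $n$, up to a constant.

Let $\fp_\ZZ=\fp\cap\End(V)$ and $\Lambda=\bigwedge^{\dim\fq}\fp_\ZZ$, with its weight filtration. The line $\det\fq\subset\Lambda_\QQ$ is a mixed Hodge substructure, of some weight $k$. Choose a generator $\xi$ of this line whose class $\bar\xi\in\Gr_k\Lambda_\QQ$ is integral and primitive. Then $\bar\xi$ is the Pl\"ucker vector of $\Gr\fq$, so
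\begin{equation}\label{eq:graded}
\|\bar\xi\|\ll n^{\kappa'}
\end{equation}
for some fixed $\kappa'$.

\medskip\noindent\textbf{Step 2. The size of $\xi$.}
The grading $Y(z)$ lies in $\fq_\RR$, so $\xi$ is one of its eigenvectors. Thus $\xi$ is the image of $\bar\xi$ under the splitting $\Gr\Lambda_\RR\to\Lambda_\RR$ defined by $Y(z)$. By Theorem \ref{thm:def}(3),
\begin{equation}\label{eq:size}
\|\xi\|\ll\|\bar\xi\|.
\end{equation}

\medskip\noindent\textbf{Step 3. Galois elements that preserve $\fq$.}
Let $\mathcal N\subset\bP(\Af)$ be the group of elements that preserve $V\otimes\hat\ZZ$ and normalize $\fq\otimes\Af$. Let $\Delta$ be the group of those $\sigma\in\Gal(\Qbar/K([x]))$ for which $\rho_x(\sigma)$ lifts to $\mathcal N$. We claim that
\begin{equation}\label{eq:index}
[\Gal(\Qbar/K):\Delta]\ll n .
\end{equation}

Call $\sigma$ and $\tau$ equivalent if $y_\sigma$ and $y_\tau$ lie in the same connected component of a fibre of $\tpsi:\cF\to\Dv$, and $\bQ^\sigma=\bQ^\tau$ as subgroups of $\bP$. The fibres of a definable map have a bounded number of components. With Lemma \ref{lem:param}(1), this shows that there are $O(n)$ classes.

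Let $\sigma$ and $\tau$ be equivalent, and let $\gamma$ be a path from $y_\sigma$ to $y_\tau$ in their common fibre. The automorphism $g=\tau_*^{-1}\gamma_*\sigma_*$ of $\VV_s\otimes\hat\ZZ$ belongs to the arithmetic monodromy group, hence to $\bP(\Af)$. It normalizes $\fq\otimes\Af$, so $g\in\mathcal N$. The image of $\gamma$ in $\Sh$ is a constant path. Therefore $\tau^{-1}\sigma$ fixes $[x]$, and the image of $g$ in $\bG(\Af)$ is $\rho_x(\tau^{-1}\sigma)$. So $\tau^{-1}\sigma\in\Delta$, which proves \eqref{eq:index}.

\medskip\noindent\textbf{Step 4. The denominator of $\xi$.}
Let $\nu$ be the least positive integer with $\nu\xi\in\Lambda$. By \eqref{eq:index} and Lemma \ref{lem:homothety}, the group
\[
B=\{a\in\hat\ZZ^\times: w(a)^b\text{ lifts to }\mathcal N\}
\]
has index $O(n)$ in $\hat\ZZ^\times$.

Let $a\in B$ and let $g\in\mathcal N$ be a lift. Then $g$ preserves $\Lambda\otimes\hat\ZZ$ and acts on $\Gr_j$ by $a^{bj}$. It preserves the line of $\xi$, so $g\xi=a^{bk}\xi$. Let $r\geq1$ be a uniform bound for the length of the weight filtration of $\Lambda$. The operator
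\[
R=\prod_{j=k-r}^{k-1}(g-a^{bj})
\]
annihilates $W_{k-1}$. If $\xi'\in W_k\Lambda$ is an integral lift of $\bar\xi$, then
\[
\prod_{j=k-r}^{k-1}(a^{bk}-a^{bj})\cdot\xi=R\xi=R\xi'\in\Lambda\otimes\hat\ZZ .
\]
Hence $\nu$ divides $(a^{l}-1)^r$ in $\hat\ZZ$, where $l=b\cdot r!$.

Let $\nu_1$ be the least positive integer with $\nu\mid\nu_1^r$. We have shown that $a^l\equiv1\pmod{\nu_1}$ for all $a\in B$. This congruence has at most $2l^{\omega(\nu_1)}$ solutions modulo $\nu_1$, where $\omega$ counts prime divisors. Therefore
\[
n\gg[\hat\ZZ^\times:B]\ge\frac{\varphi(\nu_1)}{2l^{\omega(\nu_1)}}\gg\nu_1^{1/2},
\]
and $\nu\ll n^{2r}$. Since $H(\fq)\ll\nu\|\xi\|$, the proposition follows from \eqref{eq:graded} and \eqref{eq:size}.
\end{proof}

\section{Proof of the main results}\label{sec:main}

Let $\cO$ be one of the orbits of Lemma \ref{lem:param}(2). For $q\in\cO$, the codimension $c$ of $A_q$ in $\Dv$ depends only on $\cO$. So does the codimension $c_\bN$ of its image in $\Dv_\bN$, for each $\bN$ as in \S\ref{ss:quot}. For a subvariety $C\subset\cO$, put $A_C=\bigcup_{q\in C}A_q$. Degrees are taken in a fixed projective embedding of $\cO$.

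We say that $\tpsi^{-1}(A_C)$ has \emph{dimension at least $r$ near $y\in\cF$} if it contains a complex submanifold of dimension $r$ in every neighbourhood of $y$.

\begin{proposition}\label{prop:geom}
Let $k\in\{0,1\}$, and let $\delta$ and $e$ be integers with
\[
e>\dim S-c,\qquad e+k>\dim S-m .
\]
Suppose that the following holds for a Zariski dense set of points $s\in S^\circ$. There are $y\in\cF$ above $s$ and a subvariety $C\subset\cO$, of dimension at most $k$ and degree at most $\delta$, such that $\tpsi^{-1}(A_C)$ has dimension at least $e+k$ near $y$.

Then there is a non-trivial connected normal $\QQ$-subgroup $\bN\subset\bP$ with $m_\bN<c_\bN$.
\end{proposition}

We postpone the proof to Section \ref{sec:geom}.

\subsection{Proof of Theorem \ref{thm:main}}
We argue by induction on $\dim\bP$. If $\bP$ is trivial there is no atypical pair. Suppose that $\Sigma$ is a set of absolute, isotypic and atypical pairs that is dense, in the sense that its points are Zariski dense in $S$.

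A non-dense subset of $S(\Qbar)$ has its Zariski closure defined over a number field, so the union of its Galois conjugates is still non-dense. We may therefore discard the pairs for which some conjugate of $s$ lies outside $S^\circ$. Passing to a dense subset, we may also assume that $c(\bQ)=c$ and $\dim Z(s,\bQ)=e$ are constant on $\Sigma$. Then $e>\dim S-c$. Moreover $e\ge\dim S-m$, because $Z(s,\bQ)$ contains a fibre of $\tpsi$.

\medskip\noindent\textbf{Step 1. Reduction to the hypothesis of Proposition \ref{prop:geom}.}
It suffices to find a dense set $\Sigma'$ of absolute isotypic pairs, with parameters in one orbit $\cO$ of codimension $c$, whose points satisfy the hypothesis of Proposition \ref{prop:geom} for $\cO$.

Indeed, let $\bN$ be the group given by that proposition. For $(s,\bQ)\in\Sigma'$, the pair $(s,\bQ\bN/\bN)$ is absolute and isotypic for $\VV_\bN$ by Lemma \ref{lem:stable}. Its Hodge locus contains a fibre of the period map of $\VV_\bN$, so it has dimension at least
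\[
\dim S-m_\bN>\dim S-c_\bN .
\]
All these pairs are thus atypical for $\VV_\bN$, which contradicts the induction hypothesis.

If $e>\dim S-m$, we take $k=0$ and $C=\{q\}$, and we let $\Sigma'$ be a dense subset of $\Sigma$ with parameters in one orbit. From now on we assume that $e=\dim S-m$.

\medskip\noindent\textbf{Step 2. The number of conjugates is large.}
By Proposition \ref{prop:height}, the pairs with $n(s)$ below a given bound involve only finitely many groups $\bQ\subset\bP$. These groups are proper, since $c>m\geq0$. By Lemma \ref{lem:fixedQ} such pairs are not dense. So we may assume that $n(s)$ exceeds any fixed constant on $\Sigma$.

\medskip\noindent\textbf{Step 3. Counting.}
Let $\mathcal Q$ be the finite union of the orbits of Lemma \ref{lem:param}(2) that have codimension $c$. The set
\[
\mathcal Y=\{(q,y)\in\mathcal Q\times\cF:\tpsi(y)\in A_q\}
\]
is definable. Split it into finitely many pieces, each lying over one orbit and one standard affine chart of the Grassmannian. Use real and imaginary parts as coordinates, with those of $q$ first, and decompose each piece into cells $\mathcal Y_i$. The projection of $\mathcal Y_i$ onto its image $\mathcal Q_i\subset\mathcal Q$ is a definably trivial fibration with connected fibres.

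Let $(s,\bQ)\in\Sigma$ and $n=n(s)$. By Lemma \ref{lem:stable}, all the points $(q_\sigma,y_\sigma)$ lie in $\mathcal Y$. Apply Proposition \ref{prop:height}, and Theorem \ref{thm:PW} with $\epsilon=1/(2\lambda)$. The $q_\sigma$ that lie in $\mathcal Q_i$ are covered by $O(n^{1/2})$ blocks of bounded degree contained in $\mathcal Q_i$. There are $n$ distinct points $z_\sigma$, and $n$ is large. So there are $\sigma$ and $\tau$ such that
\begin{itemize}
\item $(q_\sigma,y_\sigma)$ and $(q_\tau,y_\tau)$ lie in the same cell $\mathcal Y_i$;
\item $q_\sigma$ and $q_\tau$ lie in the same block of $\mathcal Q_i$;
\item $z_\sigma\ne z_\tau$.
\end{itemize}

\medskip\noindent\textbf{Step 4. Construction of the curve.}
Join $q_\sigma$ to $q_\tau$ in the block as in Remark \ref{rem:arcs}. Lift this path to $\mathcal Y_i$ and complete it by a path in a fibre. We obtain a definable path $(q(t),y(t))$, $0\le t\le1$, from $(q_\sigma,y_\sigma)$ to $(q_\tau,y_\tau)$.

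Let $t_0<1$ be maximal such that $\tpsi(y(t))=z_\sigma$ on $[0,t_0]$. For $t$ in a small interval $[t_0,t_1]$, the point $q(t)$ stays on one real algebraic curve of bounded degree. It therefore stays in a complex subvariety $C$, of dimension at most one and of bounded degree, of the orbit of $q_\sigma$. On this interval $\tpsi(y(t))$ lies in $A_C$, and it takes values different from $z_\sigma$ for $t$ arbitrarily close to $t_0$.

The map $\tpsi$ has constant rank $m$. So its germ at $y(t_0)$ is a submersion onto the germ $M$ at $z_\sigma$ of an $m$-dimensional submanifold. The set $M\cap A_C$ is a finite union of locally closed analytic sets, and it accumulates at $z_\sigma$. Hence it has positive dimension near $z_\sigma$.

The image germ of a map of constant rank is locally constant along each fibre. Since $y([0,t_0])$ lies in one fibre, $M$ is also the image germ at $y_\sigma$. It follows that $\tpsi^{-1}(A_C)$ has dimension at least $\dim S-m+1=e+1$ near $y_\sigma$.

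We have thus selected one conjugate $(\sigma s,\bQ^\sigma)$ of each pair of $\Sigma$. The selected pairs are dense, because their conjugates are. Let $\Sigma'$ be a dense subset of them with parameters in one orbit. It satisfies the requirement of Step 1 with $k=1$. This proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:AO}}
The variety $Z$ is defined over a number field, and absolutely special points are dense in it. We first check that (A1) holds on a finite cover of its smooth locus, for its own generic Mumford--Tate group $\bP_Z$.

Let $s$ be an absolutely special smooth point of $Z$. By comparison of dimensions, $(\MT_s)^\sigma=\MT_{\sigma s}$ for all $\sigma$. So the Galois group of $K(s)$ normalizes the torus $\MT_s$. By the reciprocity law, an open subgroup of it acts on $\Gr\VV_s$ through $\bT_s(\Af)$. An element of this subgroup acts on $\VV_s$ as $ut$, where $t\in\MT_s(\Af)$ and $u\in\bU(\Af)$ normalizes $\MT_s$. Then $u$ centralizes $\MT_s$, since the commutators lie in $\bU\cap\MT_s=1$. The weights of $\fu$ are negative, so $u=1$.

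Thus an open subgroup of the Galois group at $s$ acts through $\bP_Z(\Af)$. The geometric monodromy of a finite cover does so too. Together they generate the arithmetic monodromy of that cover over a finite extension of $K$. This gives (A1), and (A2) is inherited.

We may therefore assume that $Z=S$. For an absolutely special point $s$, the pair $(s,\MT_s)$ is absolute and isotypic, and $c(\MT_s)=\dim\Dv$. If $m<\dim\Dv$, all these pairs are atypical, contrary to Theorem \ref{thm:main}. So the period map is dominant. Its differential takes values in $F^{-1}\fp/F^0\fp$, and hence $\fp=F^{-1}\fp$. \qed

\subsection{Proof of Corollaries \ref{cor:Griff} and \ref{cor:Ceresa}}
After shrinking $S$, the cohomology of the complement of the support of $\zeta$ gives an admissible extension of $\QQ$ by $\mathbb H$, with an \'etale realization. Push it out to
\[
0\to\MM\to\VV\to\QQ\to0 .
\]
By \cite{De}, after a finite cover and an extension of $K$, the projection $\mathbb H\to\MM$ respects the \'etale structures, and the arithmetic monodromy of $\MM$ lies in $\bG(\Af)$.

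The algebra $\fu$ is a $\bG$-submodule of the generic fibre $M$ of $\MM$. It is non-zero, since otherwise $\bP$ would be reductive and the local system would split. As $M$ is simple, $\fu=M$. So $\bP$ consists of all automorphisms of the extension that act through $\bG$ on $M$ and trivially on $\QQ$. Conditions (A1) and (A2) follow.

Let $s\in S(\Qbar)$ be such that $\mathcal A_s$ has complex multiplication and a non-zero multiple of $\zeta_s$ is algebraically trivial. This multiple is the image of a divisor of degree zero on a smooth projective curve $\Gamma$ under a correspondence, all defined over $\Qbar$. The Abel--Jacobi map to extensions of mixed realizations is compatible with correspondences \cite[\S9]{Ja}. So $\VV_s$ is the push-out of an extension of $\QQ$ by $H^1(\Gamma)(1)$, compatibly in all realizations and at all conjugates of $s$.

Let $M'\subset\MM_s$ be the largest Hodge substructure of type $\{(-1,0),(0,-1)\}$. It is a sum of isotypic components, and it contains the image of $H^1(\Gamma)(1)$. We obtain a mixed Hodge substructure $V'\subset\VV_s$ that is an extension of $\QQ$ by $M'$. Each $\sigma_*$ carries $V'\otimes\Af$ to the analogous subspace at $\sigma s$.

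Let $\bQ\simeq M'\rtimes\bT_s$ be the stabilizer of $V'$ in the preimage of $\bT_s$ in $\bP_s$. The pair $(s,\bQ)$ is absolute and isotypic. The mixed Hodge structure $\fp/\fq$ contains $\MM_s/M'$, on which $F^{-1}$ is not the whole space. By Lemma \ref{lem:trans} the pair is atypical. Corollary \ref{cor:Griff} now follows from Theorem \ref{thm:main}.

For Corollary \ref{cor:Ceresa}, let $S$ be a finite cover of a dense open subset of $\mathcal M_3$ that carries a universal curve with a section. Let $\mathcal A$ be its Jacobian, $\zeta$ the Ceresa cycle, and $\MM$ the primitive quotient of $R^3\pi_*\QQ(2)$. This quotient corresponds to an irreducible representation of $\mathbf{GSp}_6$ of dimension $14$, and it has a part of type $(-2,1)$. The class of the Ceresa normal function restricts on the Torelli group to a non-zero multiple of the Johnson homomorphism \cite{Ha}. Since $\pi_1(S(\CC))$ maps onto a subgroup of finite index of the mapping class group, the class is non-zero on $S$. Curves with CM Jacobian are defined over $\Qbar$, so Corollary \ref{cor:Griff} applies. \qed

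\section{Proof of Proposition \ref{prop:geom}}\label{sec:geom}

Put $r=e+k$. Call $s\in S^\circ$ \emph{very general} if it is Hodge generic and if the period map of every $\VV_\bN$ has rank $m_\bN$ at $s$. There are only countably many groups $\bN$, so every non-empty Zariski open subset of $S_\CC$ contains very general points.

\begin{lemma}\label{lem:generic}
There are a very general point $s$, an irreducible analytic germ $Y$ at $s$ with $\dim Y\ge r$, and a subvariety $C\subset\cO$ with $\dim C\le k$, such that $\tpsi(Y)\subset A_C$.
\end{lemma}

\begin{proof}
The sets $A_C$, for $C$ of dimension at most $k$ and degree at most $\delta$, form a constructible family. Stratifying its total space gives a family $(B_t)_{t\in\mathcal T}$ of locally closed subvarieties of $\Dv$, with $\mathcal T$ of finite type. Each $A_C$ is a finite union of sets $B_t$, and each $B_t$ is contained in some $A_C$.

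With the notation of \S\ref{ss:torsor}, let $L_p$ be the germ of the leaf through $p\in\mathcal P$. Consider
\[
\mathcal E=\{(p,t)\in\mathcal P\times\mathcal T:\ \phi(p)\in B_t,\ \dim_p(L_p\cap\phi^{-1}B_t)\ge r\}.
\]
A Noetherian local ring $(R,\mathfrak m)$ has dimension at least $r$ if and only if
\[
\operatorname{length}(R/\mathfrak m^{j+1})\ge\binom{j+r}{r}\qquad\text{for all }j\ge0 .
\]
For the local ring of $L_p\cap\phi^{-1}B_t$, each of these inequalities is an upper bound for the rank of a matrix. The entries of the matrix are derivatives along $L_p$ of local equations of $\phi^{-1}B_t$. They are regular functions of $(p,t)$, because $\phi$ and the connection are algebraic. So $\mathcal E$ is Zariski closed in the variety $\{\phi(p)\in B_t\}$, and its image in $S$ is constructible.

Every point given by the hypothesis of the proposition is a limit of points of this image. The image is therefore dense, and it contains a very general point $s$. Choose $(p,t)\in\mathcal E$ above $s$. On $L_p$ we have $\phi=g\tpsi$ for some $g\in\bP(\CC)$. If $B_t\subset A_{C'}$, then $g^{-1}B_t\subset A_{g^{-1}C'}$. We take $C=g^{-1}C'$, and for $Y$ the image in $S$ of a component of $L_p\cap\phi^{-1}B_t$ of dimension at least $r$.
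\end{proof}

Let $s$, $Y$ and $C$ be as in the lemma. Let $F$ be the Zariski closure of $Y$ and $\bN$ its connected algebraic monodromy group. By Theorem \ref{thm:AS}(1), $\bN$ is normal in $\bP$ and $\tpsi(Y)$ lies in an orbit $\bN(\CC)z$. Since $\dim Y>\dim S-m$, the map $\tpsi$ is not constant on $Y$. So $\bN$ is non-trivial.

The variety $F$ lies in a fibre of the period map of $\VV_\bN$, and it passes through the very general point $s$. Hence
\begin{equation}\label{eq:upper}
\dim F\le\dim S-m_\bN .
\end{equation}

Each $A_q$ is an orbit of a subgroup of $\bP(\CC)$. So all non-empty fibres of $A_q\to\Dv_\bN$ have the same dimension, namely
\[
(\dim\Dv-c)-(\dim\Dv_\bN-c_\bN)=\dim\bN(\CC)z-(c-c_\bN).
\]
The set $\tpsi(Y)$ lies in the constructible set $A_C\cap\bN(\CC)z$. Therefore
\[
\dim\tpsi(Y)^{\mathrm{Zar}}\le k+\dim\bN(\CC)z-(c-c_\bN).
\]
Theorem \ref{thm:AS}(2) now gives
\[
\dim F\ge\dim Y-k+c-c_\bN\ge e+c-c_\bN>\dim S-c_\bN .
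\]
Together with \eqref{eq:upper}, this shows that $m_\bN<c_\bN$. \qed

\end{document}
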